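# Universality of derived categories of Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bondal asked whether the derived category of every smooth projective variety embeds in that of a smooth Fano variety. We prove this for all varieties, and all smooth proper dg categories, whose diagonal decomposes in K-theory. This includes every variety with a full exceptional collection. Over $\overline{\mathbb Q}$, the Fano variety can be taken to be a power of the blow-up of $\mathbb P^2$ at one point. For an arbitrary smooth projective variety, we construct a functor to the derived category of a Fano manifold that is fully faithful up to one error term, which can be placed in arbitrarily high degree.

## 1. Introduction

An *embedding* is a fully faithful dg functor. A category is a *Fano visitor* if it embeds in $D^b(F)$ for a smooth Fano variety $F$, called a *host*. A variety $X$ is a Fano visitor if $D^b(X)$ is. Bondal's question, recorded by Bernardara, Bolognesi and Faenzi [BBF], asks whether every smooth projective variety is a Fano visitor.

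**Previous results.** The answer is known to be positive for several families:

- plane curves and certain determinantal varieties [BBF];
- smooth complete intersections in projective space [KKLL];
- curves [FK, N];
- general Enriques surfaces [Ku, T];
- Fano varieties of lines on cubic hypersurfaces [BFR];
- K3 surfaces of Picard rank one and genus $g\not\equiv 3 \pmod 4$ [A];
- zero loci and degeneracy loci satisfying positivity conditions [KL, T].

Kiem and Lee [KL] obtained more examples by allowing orbifold hosts, and asked whether a smooth Fano variety can contain a phantom category. Orlov [O] embedded every proper category with a full exceptional collection in the derived category of a tower of projective bundles. His varieties are not Fano in general.

**New results.** Call a dg category *directed* if it is proper and has a full exceptional collection. Let $\mathbb F_1$ be the blow-up of $\mathbb P^2$ at a point.

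**Theorem A.** *Every directed category over $\mathbb C$ is a Fano visitor, with a host that is a complete intersection in a smooth projective toric variety. Every directed category over $\overline{\mathbb Q}$ embeds in $D^b(\mathbb F_1^{\,n})$ for some $n$.*

Call a class in $K_0(\mathcal C^{op}\otimes\mathcal C)$ *decomposable* if it lies in the image of $K_0(\mathcal C^{op})\otimes K_0(\mathcal C)$. Thus $D^b(X)$ has decomposable diagonal if $[\mathcal O_\Delta]\in K_0(X\times X)$ comes from $K_0(X)\otimes K_0(X)$. Combining Theorem A with a theorem of Efimov gives the next two results.

**Theorem B.** *Every smooth proper dg category over $\mathbb C$ with decomposable diagonal is a Fano visitor. A smooth proper dg category over $\overline{\mathbb Q}$ embeds in some $D^b(\mathbb F_1^{\,n})$ if and only if its diagonal is decomposable.*

In particular, the following are Fano visitors.

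1. All smooth projective varieties with a full exceptional collection. These include all rational surfaces, all smooth projective toric varieties [Ka], and $\overline M_{0,n}$.
2. All smooth projective $X$ for which $CH(X)\otimes CH(X)\to CH(X\times X)$ is onto, for instance those with an affine paving.
3. The derived categories of all finite-dimensional algebras of finite global dimension.

Moreover, the toric Fano variety $\mathbb F_1^{\,n}$ contains a phantom for large $n$.

**Theorem C.** *Let $X$ be any smooth projective complex variety, and let $d>0$ be odd. There are a smooth Fano variety $F$ and a dg functor $\Phi:D^b(X)\to D^b(F)$ such that*
$$\mathrm{RHom}(\Phi a,\Phi b)\cong \mathrm{RHom}(a,b)\oplus\mathrm{RHom}(a,b)[-d],$$
*where the inclusion of the first summand is induced by $\Phi$. In particular, $\Phi$ is fully faithful on complexes with cohomology in degrees $[0,d-1]$. Also, $D^b(X\times\mathbb A^1)$ is, up to direct summands, a Verdier quotient of the derived category of a smooth Fano variety. If $X$ is defined over $\overline{\mathbb Q}$, both Fano varieties can be taken to be powers of $\mathbb F_1$.*

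The proof of Theorem A uses a construction of hosts which also gives the following.

**Theorem D.** *Every connected component of each of the following is a Fano visitor:*

1. *a general complete intersection of nef divisors in any smooth projective toric variety;*
2. *a general linear section of the Springer resolution of the variety of $m\times n$ matrices of rank at most $r$, for any $m,n,r$ and any codimension.*

Part 2 covers both sides of every duality in [BBF], for a general linear section.

Bondal's question for arbitrary $X$ remains open. The functor in Theorem C factors through a directed category, and such a functor cannot be fully faithful unless the diagonal of $X$ is decomposable.

**Outline.** We first reduce to directed categories over $\mathbb Q(t_1,\dots,t_r)$ (§2). Using rational homotopy theory, we embed these in derived categories of finite posets twisted by a 2-cocycle (§3). We then prove Theorem D (§4), and realize twisted posets by sheaves on general toric complete intersections (§5).

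## 2. Algebraic reductions

Categories are pretriangulated and idempotent complete, functors are quasi-functors, and tensor products of dg modules are derived. Embeddings are preserved by field extensions and by tensor products of categories.

A dg algebra is *hfp* (homotopically finitely presented) if it is compact in the $\infty$-category of dg algebras. By [TV], a smooth proper dg algebra is hfp, and a module over it is perfect exactly when its total cohomology is finite-dimensional. Consequently, an embedding between smooth proper categories has both adjoints.

**Theorem 2.1** (Efimov [E1]; see also [E2]). *Let $T$ be an hfp dg algebra over a field. If the class of its diagonal bimodule is decomposable, then $\mathrm{Perf}(T)$ is, up to direct summands, a Verdier quotient of a directed category.*

**Lemma 2.2.** *Let $A$ be a smooth proper dg algebra over a field $k$, and let $B$ be a perfect $A$-bimodule such that $[A]-[B]$ is decomposable. There is a directed $k$-category $\mathcal E$ and, for each field extension $K/k$, a functor $\Phi:\mathrm{Perf}(A_K)\to\mathcal E_K$ with*
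$$\mathrm{RHom}(\Phi a,\Phi b)\cong\mathrm{RHom}(a,b)\oplus \mathrm{RHom}(a\otimes_{A_K}B_K,\,b)[-1].\tag{1}$$
*The first summand is included by $\Phi$.*

*Proof.* Take $B$ cofibrant and let $T=A\oplus B\oplus (B\otimes_AB)\oplus\cdots$ be its tensor algebra. The tensor algebra functor is left adjoint to a functor preserving filtered colimits. Hence $T$ is compact among algebras under $A$. Since $A$ is hfp, so is $T$. The exact sequence
$$0\to T\otimes_AB\otimes_AT\to T\otimes_AT\to T\to0\tag{2}$$
shows that $[T]$ is induced from $[A]-[B]$, so it is decomposable.

Theorem 2.1 gives a quotient functor $\mathcal E\to\mathrm{Perf}(T)$ with $\mathcal E$ directed. Restriction of modules along it is fully faithful, also after extension to $K$. Let $\Phi$ be restriction along the composite
$$\mathcal E_K\to\mathrm{Perf}(T_K)\to\mathrm{Perf}(A_K),$$
where the second functor comes from the augmentation. Restriction preserves finite-dimensionality, so $\Phi$ takes values in $\mathcal E_K$.

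By (2) there is a triangle
$$\mathrm{RHom}_{T_K}(a,b)\to\mathrm{RHom}_{A_K}(a,b)\to\mathrm{RHom}_{A_K}(a\otimes B_K,b).$$
The augmentation splits its first arrow. This proves (1). ∎

**Lemma 2.3.** *Let $K/k$ be a finite extension in characteristic zero. Every directed $K$-category embeds in $\mathcal E_K$ for some directed $k$-category $\mathcal E$.*

*Proof.* Write the category as $\mathrm{Perf}(A)$. Multiplication splits $K\otimes_kK$ as $K\times K'$. Correspondingly,
$$A^{op}\otimes_kA=(A^{op}\otimes_KA)\times A'.$$
The diagonal is perfect over the first factor, so $A$ is smooth and proper over $k$.

The exceptional collection gives an expression $[A]=\sum n_i[E_i\otimes_KE_i']$, with $E_i$ and $E_i'$ perfect left and right modules. Each $E_i\otimes_kE_i'$ is the direct sum of $E_i\otimes_KE_i'$ and a perfect $A'$-module. So there is a perfect $A'$-module $B$ with
$$[A]-[B]=\sum n_i[E_i\otimes_kE_i'].$$

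Apply Lemma 2.2 to $A$ and $B$ over $k$, and extend scalars to $K$. The algebra $A\otimes_kK$ has $A$ as a direct factor, cut out by an idempotent $e$. On $eB_Ke$, the original left and right actions of $K$ both agree with the new scalars, and hence with each other. But the idempotent of the factor $K\subset K\otimes_kK$ kills $B$. Thus $eB_Ke=0$.

The second summand in (1) therefore vanishes for $a,b\in\mathrm{Perf}(A)\subset\mathrm{Perf}(A\otimes_kK)$. ∎

## 3. From directed categories to twisted posets

Let $G$ be the free abelian group on $t_1,\dots,t_r$, where $r\ge0$. Let $k=\mathbb Q(t_1,\dots,t_r)$ be the fraction field of $\mathbb Z[G]$.

A *twisted poset* $\mathcal P$ is a category whose objects form a finite poset $P$, such that:

- $\mathcal P(p,q)$ is a $G$-torsor if $p\le q$, and is empty otherwise;
- composition is $G$-equivariant in each variable.

Choose elements $e_{pq}\in\mathcal P(p,q)$ with $e_{pp}=\mathrm{id}$. Then
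$$e_{qq'}e_{pq}=c(p,q,q')\,e_{pq'}$$
for a $G$-valued 2-cocycle $c$ on the order complex $|P|$. The class of $c$ in $H^2(|P|,G)$ determines $\mathcal P$ up to isomorphism.

Put $k\mathcal P(p,q)=\mathbb Z[\mathcal P(p,q)]\otimes_{\mathbb Z[G]}k$. Let $D(\mathcal P)$ be the bounded derived category of finite-dimensional covariant modules over $k\mathcal P$. Each of its objects is represented by a bounded complex of finite sums of the projectives $F_p=k\mathcal P(p,-)$.

**Proposition 3.1.** *Every directed $k$-category embeds in $D(\mathcal P)$ for some twisted poset $\mathcal P$.*

We first realize objects of $D(\mathcal P)$ as chain complexes of spaces.

A *$\mathcal P$-space* consists of:

- a compact polyhedron $Q$, with subpolyhedra $Q_p$ such that $Q_p\subset Q_q$ for $p\le q$;
- a functor $Z$ from $\mathcal P$ to topological spaces;
- natural maps $Z(p)\to Q_p$ that are principal coverings with group $G=\mathrm{Aut}(p)$.

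The complexes $C_*(Z(p))\otimes_{\mathbb Z[G]}k$ define an object $C(Z)\in D(\mathcal P)$. If $Z^0\subset Z$ is the part lying over a subpolyhedron $Q^0\subset Q$, relative chains define $C(Z,Z^0)$.

Suppose that $Q_p$ is a subpolyhedron of a compact polyhedron $B$, and that $Z(p)$ extends to a principal $G$-covering $\widetilde B\to B$. To *attach $B$ at $p$* means to replace $Q$ by $Q\cup_{Q_p}B$ and, for every $q\ge p$, to replace $Q_q$ and $Z(q)$ by
$$Q_q\cup B,\qquad Z(q)\cup\bigl(\mathcal P(p,q)\times_G\widetilde B\bigr).$$
The other values are unchanged. The result is again a $\mathcal P$-space. Below, mapping cylinders and cones are formed simplicially, after simplicial approximation.

**Lemma 3.2.** *For every $M\in D(\mathcal P)$ there are an integer $\ell$ and a pair $(Z,Z^0)$ with $C(Z,Z^0)\cong M[\ell]$.*

*Proof.* Start with the empty $\mathcal P$-space, and run through $P$ in a linear order refining the given order. At $p$, attach the mapping cylinder of a map $Q_p\to(S^1)^r$ classifying $Z(p)$. This makes $Z(p)$ contractible and does not change the values already treated. We obtain a $\mathcal P$-space $Z^0$ with all values contractible.

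For large $\ell\ge3$, a shift of $M$ is a complex of projectives in homological degrees $[\ell,2\ell-2]$. As the statement is invariant under shifts, assume that $M$ itself has this form. Adding the projective summands in order of increasing degree builds $M$ from $M_0=0$ by steps
$$M_{i+1}=\mathrm{Cone}(\alpha:F_p[n]\to M_i),\qquad \ell-1\le n\le2\ell-3 .$$

Suppose that $M_i\cong C(Z,Z^0)$, where $Z$ is obtained from $Z^0$ by attaching cells of dimension at least $\ell$. Then $Z(p)$ is $(\ell-1)$-connected. Since $k$ is flat over $\mathbb Z[G]$, we have
$$\alpha\in H_n(M_i(p))=H_n(Z(p);\mathbb Z)\otimes_{\mathbb Z[G]}k.$$
Clearing denominators shows that some $k^\times$-multiple of $\alpha$ comes from integral homology.

By the rational Hurewicz theorem [KK], the map $\pi_n(Z(p))\otimes\mathbb Q\to H_n(Z(p);\mathbb Q)$ is an isomorphism, because $n\le2\ell-2$. So for some $\lambda\in k^\times$, the class $\lambda\alpha$ is represented by a map $S^n\to Z(p)$.

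Attach at $p$ the mapping cone of the composite $S^n\to Q_p$. The relative chain complex becomes $\mathrm{Cone}(\lambda\alpha)\cong M_{i+1}$. This completes the induction. ∎

**Lemma 3.3.** *For every $M\in D(\mathcal P)$ there are a twisted poset $\mathcal P'$, an embedding $\iota:D(\mathcal P)\to D(\mathcal P')$ and an exceptional object $E\in D(\mathcal P')$ such that*
$$\mathrm{RHom}(E,\iota(-))=0,\qquad \mathrm{RHom}(\iota(-),E)\cong\mathrm{RHom}(-,M).$$

*Proof.* After a shift, $M=C(Z,Z^0)$. Triangulate $Q$ so that $Q^0$ and all the $Q_p$ are subcomplexes. Give the set
$$\{(\sigma,0):\sigma\text{ a simplex of }Q\}\ \sqcup\ \{(\sigma,1):\sigma\text{ a simplex of }Q^0\}$$
the product order, with simplices ordered by inclusion. Adjoin an element $\omega$ lying above exactly the elements $(\sigma,0)$. Call the resulting poset $S$.

On $P'=S\sqcup P$, add the relations $(\sigma,\epsilon)<p$ whenever $\sigma\subset Q_p$. Define $\mathcal P'$ to be untwisted on $S$ and equal to $\mathcal P$ on $P$. Let $\mathcal P'((\sigma,\epsilon),p)$ be the $G$-torsor of lifts of $\sigma$ to $Z(p)$. Composition is given by restricting lifts to faces and by the functor $Z$.

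Since $P$ is upward closed in $P'$, extension by zero $\iota$ sends $F_p$ to $F_p$. It is therefore an embedding, and its right adjoint is restriction to $P$.

Let $I$ be the $S$-module equal to $k$ on $\{x\le\omega\}$, with identity maps, and zero elsewhere. It is the indecomposable injective at $\omega$, so it is exceptional. Let $E$ be its derived left Kan extension to $\mathcal P'$. Kan extension from a full subcategory is fully faithful, so $E$ is exceptional. By adjunction, $\mathrm{RHom}(E,\iota(-))=0$.

It remains to compute $E|_P$. The value $E(p)$ is the bar complex with terms
$$\bigoplus_{x_0<\dots<x_n<p,\ \ x_i\in S} k\mathcal P'(x_n,p)\otimes I(x_0).$$
Let $S_p=\{x\in S:x<p\}$, and let $S_p^1\subset S_p$ consist of the elements $(\sigma,1)$. The factor $I(x_0)$ vanishes exactly when the whole chain lies in $S^1_p$. So the bar complex is the chain complex of the pair $(|S_p|,|S_p^1|)$, with local coefficients given by $Z(p)$.

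The projection $(\sigma,\epsilon)\mapsto\sigma$ is a homotopy equivalence $|S_p|\to Q_p$, because $(\sigma,0)\le(\sigma,\epsilon)$. It identifies $|S_p^1|$ with $Q^0\cap Q_p$. The resulting quasi-isomorphisms are natural in $p\in\mathcal P$. Hence $E|_P\cong C(Z,Z^0)=M$. ∎

*Proof of Proposition 3.1.* We induct on the length of a full exceptional collection $E_1,\dots,E_m$. Embed $\mathcal E'=\langle E_1,\dots,E_{m-1}\rangle$ in some $D(\mathcal P)$. The module $\mathrm{RHom}(-,E_m)$ on $\mathcal E'$ is represented by an object $M\in\mathcal E'$. Apply Lemma 3.3 to $M$.

The categories $\langle\mathcal E',E_m\rangle$ and $\langle\iota\mathcal E',E\rangle$ are both gluings of $\mathcal E'$ and $\mathrm{Perf}(k)$ along the dg module $\mathrm{RHom}(-,M)$. They are therefore equivalent [O]. ∎

We also need to subdivide. Let $\mathrm{sd}\,P$ be the poset of nonempty chains in $P$, ordered by inclusion. Let $\mu:\mathrm{sd}\,P\to P$ send a chain to its maximum.

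**Lemma 3.4.** *The restriction functor $\mu^*:D(\mathcal P)\to D(\mu^*\mathcal P)$ is an embedding.*

*Proof.* It suffices to show that the counit $L\mu_!\mu^*F_p\to F_p$ is an isomorphism. By the bar resolution, its source has value $C_*(|\Gamma|)\otimes k\mathcal P(p,q)$ at $q$, where
$$\Gamma=\{\sigma:p\le\max\sigma\le q\}.$$
This poset is empty unless $p\le q$. If $p\le q$, the map $\sigma\mapsto\sigma\cap[p,q]$ is a deformation retraction onto $\mathrm{sd}[p,q]$, which is contractible. ∎

## 4. Fano hosts from $\mathbb G_m$-actions

In this section and the next, varieties are complex.

**Proposition 4.1.** *Let $\mathbb G_m$ act on a connected smooth projective variety $M$. Let $Y\subsetneq M$ be a component of the fixed locus, such that $\mathbb G_m$ acts with weight one on its normal bundle $N$. Let $\mathcal V$ be a globally generated equivariant vector bundle such that the action on $\mathcal V|_Y$ is trivial. Assume that $-K_M-\det\mathcal V$ is ample.*

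*Then, for a general section $f$ of $\mathcal V$, each component $X$ of the zero locus of $f|_Y$ is a Fano visitor.*

*Proof.* Put $n=\operatorname{rk}N+1$ and
$$T=\bigl(M\times(\mathbb A^n\smallsetminus0)\bigr)/\mathbb G_m,\qquad \lambda\cdot(x,s)=(\lambda x,\lambda^{-1}s).$$
This is an $M$-bundle over $\mathbb P^{n-1}$. It contains $Y\times\mathbb P^{n-1}$ with normal bundle $N\boxtimes\mathcal O(-1)$. The bundle $\mathcal V$ descends to a bundle $\mathcal V_T$ on $T$.

*Sections.* Say that a section $f$ of $\mathcal V$ has degree $a$ if $f(\lambda x)=\lambda^a\,(\lambda\cdot f(x))$. For general $x\in M$, the orbit map extends to $\mathbb A^1$ and sends $0$ into $Y$. The pullback of $\mathcal V$ to this line is equivariantly trivial. Hence every nonzero homogeneous section has degree $a\ge0$.

The products $fs^\alpha$ with $|\alpha|=a$ descend to $T$. They span $H^0(T,\mathcal V_T)$ and generate $\mathcal V_T$. Sections of positive degree vanish on $Y$. So $H^0(T,\mathcal V_T)$ and $H^0(M,\mathcal V)$ have the same image in
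$$H^0(Y\times\mathbb P^{n-1},\mathcal V_T)=H^0(Y,\mathcal V).$$

*Ampleness.* Linearize $A=-K_M-\det\mathcal V$ so that it has weight zero on $Y$. The preceding argument, applied to a multiple of $A$, shows that $A_T$ is nef. It is also relatively ample over $\mathbb P^{n-1}$. Hence $A_T+h$ is ample, where $h$ is the pullback of the hyperplane class.

The class $-K_T-\det\mathcal V_T$ differs from $A_T$ by a multiple of $h$. Restricting to $\{y\}\times\mathbb P^{n-1}$ shows that this multiple is $n-\operatorname{rk}N=1$. By Bertini and adjunction, the zero locus of a general section of $\mathcal V_T$ is smooth, with ample anticanonical class.

*The embedding.* The section $f|_Y$ is transverse to zero. So a component $F$ of the zero locus in $T$ contains $X\times\mathbb P^{n-1}$, with normal bundle $\mathcal N=N|_X\boxtimes\mathcal O(-1)$. Let $j$ be this inclusion and let $\rho$ be the projection to $X$.

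As for a standard flip [BO], the object $j^*j_*\rho^*a$ has a filtration with pieces $\rho^*a\otimes\Lambda^i\mathcal N^\vee[i]$, for $0\le i\le n-1$. Since $R\Gamma(\mathbb P^{n-1},\mathcal O(-i))=0$ for $0<i<n$, only the piece $i=0$ contributes to $\mathrm{RHom}(j^*j_*\rho^*a,\rho^*b)$. Thus $j_*\rho^*$ is fully faithful. ∎

*Proof of Theorem D.* (1) Let $Y$ be the toric variety, with invariant prime divisors $\Delta_\rho$, and let $L_1,\dots,L_c$ be the nef classes. Choose integers $m_\rho\ge2$ such that $\sum m_\rho\Delta_\rho-\sum L_j$ is ample.

In the Cox presentation of $Y$, replace the variable $x_\rho$ by $m_\rho$ variables of the same weight. (This duplication is a standard operation; compare [FHN].) Let $M$ be the GIT quotient by the same torus, for the same ample character. The weights that occur have not changed, so the action on the semistable locus is still free and the GIT chambers are the same.

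Thus $M$ is a smooth projective toric variety. The $L_j$ are nef on $M$, hence globally generated. The class $-K_M-\sum L_j=\sum m_\rho\Delta_\rho-\sum L_j$ is ample. Let $\mathbb G_m$ scale the additional variables, whose common zero locus is $Y$. Every section of $\mathcal V=\bigoplus L_j$ on $Y$ extends to $M$, so Proposition 4.1 applies.

In this case $T$ is toric. The zero locus in $T$ is connected, by the Koszul complex and Kodaira vanishing. So the host is a complete intersection in $T$.

(2) The Springer resolution is $Y=\mathbb P(\mathcal Q^{\oplus n})$, over the Grassmannian of rank $r$ quotients $\mathcal Q$ of $\mathbb C^m$. Here $\mathbb P$ parametrizes rank one quotients. A linear section is the zero locus of a section of $\mathcal O(H)^{\oplus c}$, where $H$ is the tautological class [BBF].

Let $M=\mathbb P(\mathcal Q^{\oplus n}\oplus\mathcal O^{\oplus b})$, over the Grassmannian of rank $r$ quotients of $\mathbb C^m\oplus\mathbb C^a$. Scale the added summands so that the normal bundle $\mathcal Q^{\oplus a}\oplus\mathcal O(H)^{\oplus b}$ of $Y$ has weight one. The bundle $\mathcal O(H)$ is globally generated, and its sections extend from $Y$ to $M$. Finally,
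$$-K_M-cH=(nr+b-c)H+(m+a-n)\,c_1(\mathcal Q)$$
is ample for large $a$ and $b$. So Proposition 4.1 applies again. ∎

## 5. Realizing a 2-cocycle by sheaves

### 5.1. Fractional divisors

**Lemma 5.1.** *Let $Y$ be a smooth projective toric variety and let $n\ge2$. There is a surjective toric morphism $g:Y'\to Y$, with $Y'$ smooth and projective, that has the following property. To each invariant divisor $D$ on $Y$ with coefficients in $\frac1n\mathbb Z$, one can assign an integral invariant divisor $D'$ on $Y'$ so that*
$$Rg_*\mathcal O(D_2'-D_1')=\mathcal O(\lfloor D_2-D_1\rfloor).$$
*The identification is given by pullback of rational functions.*

*Proof.* Take coordinates $x_l,s_l$ on $\mathbb A^{2n}$, indexed by $l\in\mathbb Z/n$. Let $\mathbb G_m^n$ act by
$$x_l\mapsto h_lh_{l-1}^{-1}x_l,\qquad s_l\mapsto h_ls_l.$$
These are representations of a framed cyclic quiver. For the character $\prod h_l$, a representation is semistable exactly when the framing generates it. This means that $s\neq0$ and $(x_l,s_l)\ne(0,0)$ for every $l$.

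The action on this locus is free. The quotient $R$ is a smooth toric variety, and the invariant $x=x_1\cdots x_n$ is a projective morphism $R\to\mathbb A^1$. Its fibre over $1$ is $\mathbb P^{n-1}$. Put $R_l=\{x_l=0\}$. We claim that
$$R\Gamma\bigl(R,\mathcal O(R_{a+1}+\dots+R_{a+e})\bigr)=\mathbb C[x]\qquad(0\le e<n).\tag{3}$$

The cohomology is graded by the Laurent monomials $\prod x_l^{\xi_l}s_l^{\sigma_l}$ having the same weight $(w_l)$ as $x_{a+1}\cdots x_{a+e}$. These satisfy
$$\xi_l-\xi_{l+1}+\sigma_l=w_l,\qquad\text{where } w_l\ge-1\text{ and }\textstyle\sum w_l=0.$$
A monomial contributes the shifted reduced cohomology of the simplicial complex that the fan induces on the variables with negative exponent [CLS, Theorem 9.1.3]. That complex is a cone, and so contributes nothing, unless this set of variables is a union of primitive collections. The primitive collections here are the pairs $\{x_l,s_l\}$ and the set $\{s_1,\dots,s_n\}$.

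Since $\sum\sigma_l=0$, not all the $\sigma_l$ are negative. So the negative set of a contributing monomial is a union of pairs. If it contains the pair with index $l$, then
$$\xi_{l+1}=\xi_l+\sigma_l-w_l\le-1,$$
so it also contains the pair with index $l+1$. It would then contain every pair, which is impossible.

Hence all exponents are nonnegative, $\sigma=0$, and the monomial is $x_{a+1}\cdots x_{a+e}$ times a power of $x$. This proves (3).

Let $\mathbb G_m$ act on $R$ by scaling $x_1$, so that $R\to\mathbb A^1$ is equivariant. Write the Cox presentation of $Y$ as $U/\mathbb H$, with $U\subset\mathbb A^\nu$ and $\mathbb H\subset\mathbb G_m^\nu$. Define
$$Y'=(U\times_{\mathbb A^\nu}R^\nu)/\mathbb H.$$
Over an affine chart $\mathbb A^b\subset Y$, this is $R^b\times(\mathbb P^{n-1})^{\nu-b}$.

Each invariant prime divisor $\Delta\subset Y$ pulls back to a sum $\Delta_1+\dots+\Delta_n$, corresponding to the $R_l$. For $a\in\mathbb Z$, define $\Delta^{(a)}$ by $\Delta^{(0)}=0$ and $\Delta^{(a)}-\Delta^{(a-1)}=\Delta_{a\bmod n}$. For $D=\sum\frac{a_\Delta}n\Delta$, put $D'=\sum\Delta^{(a_\Delta)}$.

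If $a'-a=un+e$ with $0\le e<n$, then
$$\Delta^{(a')}-\Delta^{(a)}=u\,g^*\Delta+\Delta_{a+1}+\dots+\Delta_{a+e}.$$
The lemma now follows from (3), the projection formula, and the Künneth formula on each chart. ∎

### 5.2. The construction

**Proposition 5.2.** *Let $P$ be a finite poset, let $c$ be an integral 2-cocycle on $|P|$, and let $t\in\mathbb C$ be transcendental. For every sufficiently large $m$, there exist:*

- *a smooth projective variety $W$, with a Fano host that is a complete intersection in a smooth projective toric variety;*
- *sheaves $A_p$ on $W$, indexed by $p\in\mathrm{sd}^mP$;*
- *a cocycle $c'$ on $\mathrm{sd}^mP$, cohomologous to $(\mu^m)^*c$;*

*such that, for all $p\le q\le q'$,*
$$\mathrm{RHom}(A_p,A_q)=\mathbb C\,e_{pq},\qquad e_{qq'}e_{pq}=t^{c'(p,q,q')}e_{pq'}.$$

*Proof.* We may assume that $P$ has at least two elements.

**Step 1: functions on the order complex.** Extend $c$ to an alternating cochain, equal to zero on triples that do not span a 2-simplex. Let $\lambda_v$, for $v\in P$, be the barycentric coordinates on $|P|$. Define continuous functions
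$$\theta_{uv}=\sum_{w\in P}c(u,v,w)\lambda_w.$$
At every point where $\lambda_u,\lambda_v,\lambda_w$ are all positive, the cocycle identity gives
$$\theta_{uv}+\theta_{vw}-\theta_{uw}=c(u,v,w).\tag{4}$$

Regard $p\in\mathrm{sd}^mP$ as a closed simplex of the $(m-1)$-st barycentric subdivision of $|P|$. Let $b_p$ be its barycentre. Put
$$I(p)=\{v:\lambda_v>0\text{ on all of }p\},\qquad J(p)=P\smallsetminus I(p).$$
For large $m$, each $I(p)$ is a nonempty chain in $P$. If $p\le q$, then $I(q)\subset I(p)$.

Hence $i_p=\min I(p)$ defines a monotone map $i:\mathrm{sd}^mP\to P$. Both $i$ and $\mu^m$ are simplicial approximations of the identity of $|P|$. So $c'=i^*c$ is cohomologous to $(\mu^m)^*c$.

**Step 2: rational divisors.** Consider the torus
$$\Bigl\{z\in\mathbb G_m^P:\ \prod_{v} z_v=1\Bigr\}.$$
Choose a smooth projective toric compactification $Y$ on which every $z_v$ extends to a morphism to $\mathbb P^1$. This choice does not depend on $m$. Let $\partial$ be the reduced toric boundary.

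For $J\subsetneq P$, let $Y_J\subset Y$ be the open set where $z_v\in\mathbb G_m$ for all $v\in J$. These characters are part of a basis of the character lattice. So $Y_J$ is the product of $\mathbb G_m^J$ with a smooth projective toric variety.

Put $\varepsilon=1/(\dim|P|+2)$, and define $\mathbb Q$-divisors
$$L_p=\sum_{v\in I(p)}\theta_{i_pv}(b_p)\operatorname{div}z_v+\varepsilon\,(\dim p)\,\partial .$$
We claim that, for large $m$ and all $p\le q$,
$$\lfloor L_q-L_p\rfloor=\sum_{v\in I(q)}c(i_p,i_q,v)\operatorname{div}z_v\qquad\text{on }Y_{J(q)}.\tag{5}$$

This is clear for $p=q$, so let $p<q$. On $Y_{J(q)}$ we have $\operatorname{div}z_v=0$ for $v\in J(q)$, and therefore $\sum_{v\in I(q)}\operatorname{div}z_v=0$. For $v\in I(q)$, equation (4) at $b_p$ gives
$$\theta_{i_qv}(b_q)-\theta_{i_pv}(b_p)=c(i_p,i_q,v)-\theta_{i_pi_q}(b_p)+\eta_v,$$
where $\eta_v=\theta_{i_qv}(b_q)-\theta_{i_qv}(b_p)$. The term $\theta_{i_pi_q}(b_p)$ is independent of $v$, so it contributes nothing. Thus, on $Y_{J(q)}$, the divisor $L_q-L_p$ is the right side of (5) plus
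$$\sum_{v\in I(q)}\eta_v\operatorname{div}z_v+\varepsilon(\dim q-\dim p)\,\partial.$$

The points $b_p$ and $b_q$ both lie in $q$, whose diameter tends to zero as $m$ grows. So for large $m$, all coefficients of the first sum have absolute value at most $\varepsilon$. The coefficients of the whole remainder then lie in $[0,1)$. This proves (5).

Apply Lemma 5.1 with a common denominator of the $L_p$. We obtain $g:Y'\to Y$ and integral divisors $L_p'$.

**Step 3: the variety $W$.** Let $\mathbb F_1\to\mathbb P^2$ be the blow-up of $[1:0:0]$. For each $v\in P$, take a general surface
$$S_v=\{\ell_{v0}w_0+\ell_{v1}w_1+\ell_{v2}w_2=0\}\subset\mathbb P^1\times\mathbb F_1.$$
Here the $\ell_{vj}$ are linear forms on $\mathbb P^1$, and the $w_j$ are the coordinates of $\mathbb P^2$.

The map $S_v\to\mathbb P^1$ is a $\mathbb P^1$-bundle blown up at one point. The exceptional curve $E_v$ lies over the zero $\tau_v\in\mathbb G_m$ of $\ell_{v0}$. Using the maps $z_v\circ g$, set
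$$W=Y'\times_{(\mathbb P^1)^P}\prod_vS_v\ \subset\ Y'\times\mathbb F_1^{\,P},$$
and let $\pi:W\to Y'$ be the projection.

The maps $z_v\circ g$ have connected fibres. So the equations of $W$ are general members of complete base-point-free linear systems on the toric variety $Y'\times\mathbb F_1^{\,P}$. Also, $W$ is connected, since $\pi$ has connected fibres. By Theorem D(1), $W$ is smooth and has a host of the required kind whenever the $\ell_{vj}$ lie in a certain dense open set.

On that open set the function $\prod_v\tau_v$ is nonconstant, so it takes a transcendental value. The toric data are defined over $\mathbb Q$. After conjugating $W$ and its host by an automorphism of $\mathbb C$, we may therefore assume that
$$\prod_v\tau_v=t.$$

**Step 4: the sheaves.** For $J\subsetneq P$, let
$$H_J=\{z_v=\tau_v\text{ for all }v\in J\}\subset Y_J.$$
This is a smooth projective toric variety, so $R\Gamma(H_J,\mathcal O)=\mathbb C$.

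Let $E_J\subset W$ be the intersection of the preimages of the curves $E_v$ with $v\in J$. It has codimension $\#J$. Hence $\mathcal O_{E_J}$ is the derived pullback of the corresponding structure sheaf on $\prod S_v$.

On $S_v$, the derived pushforwards to $\mathbb P^1$ of
$$R\mathcal Hom(\mathcal O,\mathcal O),\qquad R\mathcal Hom(\mathcal O,\mathcal O_{E_v}),\qquad R\mathcal Hom(\mathcal O_{E_v},\mathcal O_{E_v})$$
are $\mathcal O$, $\mathcal O_{\tau_v}$ and $\mathcal O_{\tau_v}$ respectively. The last of these uses that $E_v$ is a $(-1)$-curve. The maps $S_v\to\mathbb P^1$ are flat, so base change and the Künneth formula give
$$R\pi_*R\mathcal Hom(\mathcal O_{E_J},\mathcal O_{E_{J'}})=Lg^*\mathcal O_{H_{J'}}\qquad\text{for }J\subset J'\subsetneq P.$$

Define
$$A_p=\mathcal O_{E_{J(p)}}\otimes\pi^*\mathcal O(L_p').$$
For $p\le q$, the projection formula, Lemma 5.1 and (5) give
$$\mathrm{RHom}(A_p,A_q)=R\Gamma\bigl(H_{J(q)},\mathcal O(\lfloor L_q-L_p\rfloor)\bigr)\cong R\Gamma(H_{J(q)},\mathcal O)=\mathbb C.$$
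By (5), a generator is given by restriction to $E_{J(q)}$ followed by multiplication by
$$e_{pq}=\prod_{v\in I(q)}(z_v/\tau_v)^{-c(i_p,i_q,v)}.$$

**Step 5: composition.** Let $p\le q\le q'$. The ratio $e_{qq'}e_{pq}/e_{pq'}$ is a Laurent monomial in the $z_v/\tau_v$. For $v\in I(q')$, the vertices $i_p,i_q,i_{q'},v$ all lie in the chain $I(p)$. By the cocycle identity, the exponent of $z_v/\tau_v$ is
$$-c(i_q,i_{q'},v)-c(i_p,i_q,v)+c(i_p,i_{q'},v)=-c'(p,q,q').$$

Now $\prod_{v\in P}z_v/\tau_v=t^{-1}$. So the ratio equals $t^{c'(p,q,q')}$ times a Laurent monomial in the $z_v/\tau_v$ with $v\in J(q')$. That monomial is identically $1$ on $E_{J(q')}$. This proves the composition formula. ∎

## 6. Proofs of the main theorems

**Proof of Theorem A.** Let $\mathcal C$ be a directed category over $\mathbb C$. A strictly unital minimal $A_\infty$-model of its exceptional collection has finitely many structure constants. So $\mathcal C$ is defined, as a directed category, over a finitely generated field $K\subset\mathbb C$. Write $K$ as a finite extension of $k=\mathbb Q(t_1,\dots,t_r)$, with the $t_s$ algebraically independent.

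By Lemma 2.3 and Proposition 3.1, $\mathcal C$ embeds in $D(\mathcal P)\otimes_k\mathbb C$ for some twisted poset $\mathcal P$. Write its cocycle as $t_1^{c_1}\cdots t_r^{c_r}$, with each $c_s$ integral.

Choose $m$ so large that Proposition 5.2 applies to every pair $(c_s,t_s)$. It gives varieties $W_s$ and sheaves $A_p^{(s)}$, indexed by $P'=\mathrm{sd}^mP$. By Lemma 3.4, it suffices to embed $D(\mathcal P')\otimes_k\mathbb C$, where $\mathcal P'=(\mu^m)^*\mathcal P$.

Let $E\subset\mathbb F_1$ be the exceptional curve. Then
$$R\Gamma(\mathcal O)=R\Gamma(\mathcal O(E))=\mathbb C,\qquad R\Gamma(\mathcal O(-E))=0.$$
For $p\in P'$, let $B_p$ be the line bundle on $\mathbb F_1^{\,P'}$ whose factor with index $u$ is $\mathcal O(E)$ if $u\le p$, and $\mathcal O$ otherwise. Then $\mathrm{RHom}(B_p,B_q)$ is $\mathbb C$ if $p\le q$, and is zero otherwise. The canonical generators compose to canonical generators.

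It follows that the sheaves
$$A_p^{(1)}\boxtimes\dots\boxtimes A_p^{(r)}\boxtimes B_p\qquad\text{on}\qquad W_1\times\dots\times W_r\times\mathbb F_1^{\,P'}$$
form a strong exceptional collection, whose category of morphisms is $k\mathcal P'\otimes_k\mathbb C$. Their derived duals have the same morphisms as the projectives $F_p$. So they generate a subcategory equivalent to $D(\mathcal P')\otimes_k\mathbb C$.

Replacing each $W_s$ by its Fano host gives a Fano host for $\mathcal C$. It is a product of toric complete intersections, and hence is one itself.

Over $\overline{\mathbb Q}$, the field $K$ is a number field and $r=0$. No factors $W_s$ occur, and the same argument embeds $\mathcal C$ in $D^b(\mathbb F_1^{\,P})$. ∎

**Proof of Theorem B.** Lemma 2.2 with $B=0$ embeds the category in a directed category, and Theorem A applies.

Conversely, $\mathbb F_1^{\,n}$ has a full exceptional collection, so its diagonal is decomposable. Applying the projection functors to this decomposition gives one for any admissible subcategory. ∎

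Among the examples following Theorem B, item 1 is immediate. For item 2, surjectivity on Chow groups implies surjectivity of $K_0(X)\otimes K_0(X)\to K_0(X\times X)$, by induction on the dimension of supports. For item 3, the diagonal has a finite resolution by sums of bimodules $Ae\otimes fA$, with $e$ and $f$ idempotents.

For the phantom, Krah [Kr] constructs a non-full exceptional collection of line bundles of maximal length on the blow-up of $\mathbb P^2$ at ten general points. His construction requires finitely many cohomology vanishings, so the points can be chosen over $\overline{\mathbb Q}$. Theorem A embeds the derived category of this surface, and therefore its phantom, in some $D^b(\mathbb F_1^{\,n})$.

**Proof of Theorem C.** We use the categorical analogue of Mather's trick for killing Wall's finiteness obstruction. Write $D^b(X)=\mathrm{Perf}(A)$, and take $B=A[d-1]$. Since $d-1$ is even, $[A]-[B]=0$.

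Lemma 2.2 gives a functor from $D^b(X)$ to a directed category $\mathcal E$, and (1) becomes the stated formula. Compose this functor with the embedding $\mathcal E\subset D^b(F)$ of Theorem A. If $a$ and $b$ have cohomology in degrees $[0,d-1]$, then $\mathrm{Hom}(a,b[-d])=0$, so $\Phi$ is fully faithful on such complexes.

For $d=1$, the tensor algebra in Lemma 2.2 is $A[x]$, and $\mathrm{Perf}(A[x])=D^b(X\times\mathbb A^1)$. Up to direct summands, this category is a quotient of $\mathcal E$. The admissible subcategory $\mathcal E\subset D^b(F)$ is in turn a quotient of $D^b(F)$.

If $X$ is defined over $\overline{\mathbb Q}$, we run the same argument over that field and use the second assertion of Theorem A. ∎
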